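\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{known}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HT}{\mathcal{H}_T}
\newcommand{\AT}{\mathcal{A}_T}
\newcommand{\KT}{\mathcal{K}_T}
\newcommand{\MT}{\mathcal{M}_T}
\newcommand{\bp}{\bar\varphi}
\newcommand{\Pek}{\mathrm{Pek}}
\newcommand{\eP}{e_{\Pek}}
\newcommand{\phP}{\varphi_{\Pek}}
\newcommand{\psP}{\psi_{\Pek}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\infspec}{inf\,spec}
\DeclareMathOperator{\Err}{Err}

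\begin{document}

\title[Quasi-Particle Weight of the Polaron]{The Strongly Coupled Polaron in $\R^3$: Sharp Asymptotics of the Quasi-Particle Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quasi-particle weight of the Fr\"ohlich polaron on $\R^3$ is asymptotic to $C\alpha^3e^{-S\alpha^2}$ at strong coupling, and identify both constants. The rate $S$ is the action of an imaginary-time trajectory, and is strictly smaller than the value predicted by the Pekar ansatz. The proof rests on an evaluation of Feynman's polaron path integral up to a factor $1+o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

An electron in a polar crystal surrounds itself with a cloud of optical phonons. The resulting quasi-particle, the polaron, is modeled by the Fr\"ohlich Hamiltonian, which depends on a single coupling constant $\alpha$. It is characterized by three numbers, which describe the lowest pole of the one-electron Green function. The position of the pole is the ground state energy, its curvature in the momentum gives the effective mass, and its residue is the \emph{quasi-particle weight} $Z$. This weight, also called the vacuum overlap, is the probability of finding the bare electron in the ground state. It is also the intensity of the zero-phonon line of the spectral function (see \cite{MPSS} for numerical results).

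For the first two quantities the limit $\alpha\to\infty$ is well understood. To leading order the energy is given by Pekar's classical approximation \cite{DV,LT}. The quantum correction to it was established in bounded domains in \cite{FrS}, on the torus by Feliciangeli and Seiringer \cite{FeS}, and on $\R^3$ in \cite{BS1,MMS}. The Landau--Pekar formula for the effective mass was proved in \cite{BS2,Br}; see also \cite{BMSV}. The excited eigenvalues at zero momentum were determined in \cite{MS,Mit}.

Much less is known about $Z$. It plays a central role in the renewal approach to the polaron \cite{MV,Pol}, and it is bounded by the ratio of the bare to the effective mass \cite{Pol}, so it tends to zero. The Pekar ansatz suggests that it is exponentially small in $\alpha^2$, but we are not aware of a result identifying even the exponential rate. Expansions of the energy cannot detect such a quantity, since they control the ground state only up to powers of $\alpha^{-1}$.

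In this paper we determine the asymptotics of $Z$, including the prefactor and the dependence on the momentum, for the model on $\R^3$ without cutoffs. The Pekar ansatz, which predicts the energy and the mass correctly, turns out to underestimate $Z$ by an exponentially large factor. The correct rate comes from a time-dependent version of Pekar's variational problem. The main step is a sharp evaluation of Feynman's path integral \cite{Fey}, whose strong-coupling behavior Donsker and Varadhan \cite{DV} found on the logarithmic scale. We obtain its value up to a factor $1+o(1)$, uniformly for times up to a small power of $\alpha$.

\section{Setting and Main Results}

\subsection{The Model}
We use the units of \cite{FeS} and write $f^y=f(\,\cdot\,-y)$. The Fr\"ohlich Hamiltonian is defined, as a quadratic form on $L^2(\R^3)\otimes\mathcal F(L^2(\R^3))$, by
\begin{equation}
\HH=-\Delta+\mathbb N-a(v^x)-a^\dagger(v^x),\qquad v(y)=\frac1{2\pi^2|y|^2}.
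\end{equation}
Here $[a(f),a^\dagger(g)]=\alpha^{-2}\ip fg$, and $\alpha^2\mathbb N$ counts the phonons. Note that $v*v=V$, where $V(x):=(4\pi|x|)^{-1}$. At total momentum $P$ the Hamiltonian reduces to the operator
\[
\HH(P)=(P-P_f)^2+\mathbb N-a(v)-a^\dagger(v)
\]
on Fock space, with $P_f$ the momentum of the phonons. Let $E_\alpha(P):=\infspec\HH(P)$ and $E_\alpha:=E_\alpha(0)$. With $\Omega$ the vacuum, the quasi-particle weight and the imaginary-time Green function are
\begin{equation}
Z_\alpha(P):=\|\one_{\{E_\alpha(P)\}}(\HH(P))\,\Omega\|^2,\qquad G_\alpha(P,T):=\ip{\Omega}{e^{-\alpha^2T\HH(P)}\Omega}.
\end{equation}
Thus $T$ is measured in units of the inverse phonon frequency. Let $\mathsf E_x$ be the expectation for Brownian motion $\omega$ with generator $\alpha^2\Delta$, started at $x$. Feynman's formula (see \cite{Fey,DS} and \cite[Theorem 2]{Pol}) reads
\begin{equation}\label{FK}
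G_\alpha(P,T)=\mathsf E_0\big[e^{iP\cdot\omega_T}e^{\mathcal I(\omega)}\big],\qquad \mathcal I(\omega):=\frac{\alpha^2}2\int_0^T\!\!\int_0^Te^{-|t-s|}V(\omega_t-\omega_s)\,ds\,dt .
\end{equation}

\subsection{The Pekar Action}
For real $\varphi\in L^2(\R^3)$ let
\[
W_\varphi:=2(-\Delta)^{-1/2}\varphi,\qquad h_\varphi:=-\Delta-W_\varphi,\qquad e(\varphi):=\infspec h_\varphi .
\]
The Pekar energy $\eP<0$ is the minimum of $\|\varphi\|_2^2+e(\varphi)$. By \cite{Lieb} it is attained exactly at the translates of $\phP=(-\Delta)^{-1/2}\psP^2$, where the ground state $\psP$ of $h_{\phP}$ is radial and decreasing. Ground states are always taken positive and normalized. The scaling $\varphi\mapsto\lambda^3\varphi(\lambda\,\cdot\,)$ shows that
\begin{equation}\label{scal}
\|\phP\|_2^2=2\|\nabla\psP\|_2^2=2|\eP|,\qquad 0\ge e(\varphi)\ge3\eP\big(\|\varphi\|_2/\|\phP\|_2\big)^{4/3},
\end{equation}
with $e(\phP)=3\eP$. If $h_\varphi$ has a ground state $\psi$ with reduced resolvent $\mathcal R=(1-|\psi\rangle\langle\psi|)/(h_\varphi-e(\varphi))$, we set
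\[
K_\varphi:=4(-\Delta)^{-1/2}\psi\,\mathcal R\,\psi(-\Delta)^{-1/2}.
\]

Let $\HT$ be the real Hilbert space $H^1([0,T];L^2(\R^3))$ with the norm
\[
\|\varphi\|^2:=\|\varphi_0\|_2^2+\|\varphi_T\|_2^2+\int_0^T\big(\|\partial_t\varphi_t\|_2^2+\|\varphi_t\|_2^2\big)dt .
\]
Norms and inner products of paths always refer to $\HT$. We define the \emph{Pekar action} and its infimum by
\begin{equation}
\AT(\varphi):=\|\varphi\|^2+\int_0^Te(\varphi_t)\,dt,\qquad A_T:=\inf\AT .
\end{equation}
We write $\hat f(P)=\int e^{-iP\cdot x}f(x)dx$. The letters $c$ and $C$ denote positive constants that are \emph{universal}, i.e., independent of $\alpha$, $P$, $t$ and $T\ge1$. The notation $a\asymp b$ means $cb\le a\le Cb$.

\begin{theo}[Uniqueness of Minimizers and Coercivity for $\AT$]\label{thm:cl}
For every $T\ge1$ there is a path $\bp\in\HT$ of radial fields such that the set of minimizers of $\AT$ equals $\MT:=\{\bp^y\,|\,y\in\R^3\}$. Moreover:
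\begin{itemize}
\item[(i)] For all $\varphi\in\HT$,
\begin{equation}\label{coerc}
\AT(\varphi)-A_T\ge c\min\{T^{-2}\dist^2(\varphi,\MT),\,T^{-6}\}.
\end{equation}
\item[(ii)] Define $\KT$ on $\HT$ by $\ip\xi{\KT\xi}=\int_0^T\ip{\xi_t}{K_{\bp_t}\xi_t}dt$, and let $\Pi$ be the orthogonal projection onto the span of $\partial_1\bp,\partial_2\bp,\partial_3\bp$. Then
\begin{equation}\label{hess}
\Tr\KT\le CT,\qquad\KT\Pi=\Pi,\qquad0\le\KT-\Pi\le1-cT^{-2}.
\end{equation}
\item[(iii)] Let $\psi_0^{(T)}$ be the ground state of $h_{\bp_0}$. There are a number $S$ and a radial function $\psi_*\in L^1(\R^3)$ with $\hat\psi_*>0$ such that
\begin{equation}\label{limit}
|A_T-T\eP-S|+\|\psi_0^{(T)}-\psi_*\|_1\le Ce^{-c\sqrt T},
\end{equation}
and
\begin{equation}\label{Sbounds}
0.88\,\|\phP\|_2^2<S<0.93\,\|\phP\|_2^2 .
\end{equation}
\end{itemize}
\end{theo}

Both $S$ and $\psi_*$ come from the self-consistent ground state problem
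\begin{equation}\label{half}
\Big(-\Delta-\int_0^\infty e^{-|t-s|}\,V*\psi_s^2\,ds\Big)\psi_t=e_t\psi_t,\qquad t\ge0,
\end{equation}
which we solve by a convergent iteration in Lemma \ref{lem:fix}. In terms of its solution,
\begin{equation}\label{Sformula}
\psi_*=\psi_0,\qquad S=\frac23\int_0^\infty(e_t-3\eP)\,dt .
\end{equation}

\subsection{Main Results}
By \eqref{hess}, the following quantity is finite and positive:
\begin{equation}
J_T:=\pi^{-3/2}\,\|\partial_1\bp\|^3\,\det(1-\KT+\Pi)^{-1/2}.
\end{equation}
It does not depend on $\alpha$. The determinant is that of the Hessian $1-\KT$ of $\AT$, with its three zero modes removed.

\begin{theo}[The Path Integral]\label{thm:G}
As $\alpha\to\infty$, uniformly in $1\le T\le\alpha^{1/20}$ and $P\in\R^3$,
\begin{equation}\label{Gasy}
G_\alpha(P,T)=\alpha^3J_T\,e^{-\alpha^2A_T}\Big(\hat\psi_0^{(T)}(P)^2+O(\alpha^{-1/20})\Big).
\end{equation}
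\end{theo}

\begin{theo}[The Quasi-Particle Weight]\label{thm:Z}
The limit $C_*:=\lim_{T\to\infty}J_T^2/J_{2T}$ exists and lies in $(0,\infty)$. As $\alpha\to\infty$, uniformly for $P$ in bounded sets,
\begin{equation}\label{Zasy}
Z_\alpha(P)=C_*\,\hat\psi_*(P)^2\,\alpha^3\,e^{-S\alpha^2}\big(1+O(\alpha^{-1/20})\big).
\end{equation}
\end{theo}

\begin{rem}[Comparison with the Pekar Ansatz]
In the Pekar ansatz the phonons are in a coherent state, so their number is Poisson distributed with mean $\alpha^2\|\phP\|_2^2$. After projecting onto total momentum $P$, this gives a weight proportional to $\hat\psi_{\Pek}(P)^2\alpha^3\exp(-\alpha^2\|\phP\|_2^2)$. By \eqref{Sbounds}, that exponent is wrong. In the conventions of the physics literature, where the energy is approximately $-0.1085\,\alpha^2$, the ansatz gives $-\log Z\approx0.217\,\alpha^2$. The true coefficient lies between $0.190$ and $0.202$. Bounded $P$ corresponds to momenta of order $\alpha$ in those conventions.
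\end{rem}

\subsection{Proof Strategy and Structure of the Paper}
Section \ref{sec:cl} contains the proof of Theorem \ref{thm:cl}. We show that the Euler--Lagrange equation, restricted to radial decreasing densities, is a contraction for a metric defined through dilations. We then bound the Hessian at the fixed point. For non-zero angular momentum this is a quantitative, time-dependent version of Lenzmann's Perron--Frobenius argument \cite{Len}. In the radial sector we use the generator of dilations, as is done for static problems in \cite{Len,XZZ}. The resulting local bound becomes global because the sublevel sets of $\AT$ are connected.

Section \ref{sec:main} contains the proofs of Theorems \ref{thm:G} and \ref{thm:Z}. We write \eqref{FK} as a Gaussian integral over the phonon field and apply Laplace's method. The classical theory \cite{ER,Bol} does not cover our situation: the fields are distributions, the manifold of minimizers is not compact, the integrand depends on $\alpha$ through the motion of the electron, and $T$ diverges. As in \cite{FrS,FeS}, we separate an inner from an outer region by means of a weak norm. Ours is modeled on the commutator method of \cite{LY}, and makes an ultraviolet cutoff unnecessary. The outer region is controlled by Borell's inequality \cite{Bor}. In the inner region we remove the zero modes with a collective coordinate (compare \cite{GS,FeS,Mit}) and prove an adiabatic theorem in imaginary time. Earlier results on the strong-coupling spectrum enter only in the last step, where we isolate the contribution of the ground state to $G_\alpha$. They are stated as Theorem A in Section \ref{sec:Z}.

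\section{Properties of the Pekar Action}\label{sec:cl}

The scalar version of $\HT$ has the reproducing kernel $\frac12e^{-|t-s|}$. Hence, for a family of densities $\rho=(\rho_t)$, the path
\[
\Sigma[\rho]_t:=\frac12\int_0^Te^{-|t-s|}(-\Delta)^{-1/2}\rho_s\,ds
\]
satisfies
\begin{equation}\label{Sigma}
\ip{\Sigma[\rho]}\varphi=\frac12\int_0^T\ip{\rho_t}{W_{\varphi_t}}dt,\qquad\|\Sigma[\rho]\|^2=\frac12\iint e^{-|t-s|}\ip{\rho_t}{V*\rho_s}\,ds\,dt .
\end{equation}
The map $\Sigma$ is bounded from $L^2([0,T];L^{6/5})$ to $\HT$. For normalized real $\psi_t\in H^1(\R^3)$, let
\[
\mathcal P(\psi):=\int_0^T\|\nabla\psi_t\|_2^2\,dt-\|\Sigma[\psi^2]\|^2 .
\]
Completing the square gives
\begin{equation}\label{square}
\AT(\varphi)\le\|\varphi\|^2+\int_0^T\ip{\psi_t}{h_{\varphi_t}\psi_t}dt=\mathcal P(\psi)+\|\varphi-\Sigma[\psi^2]\|^2,
\end{equation}
with equality if each $\psi_t$ is the ground state of $h_{\varphi_t}$. Since $e$ is concave and locally bounded on $L^2$, the functional $\AT$ is continuous.

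\subsection{The Self-Consistency Equation}\label{sec:fix}
For a radial integrable function $\nu$ let $m_\nu(r):=\int_{B_r}\nu$, where $B_r=\{|x|<r\}$. Newton's theorem states that
\begin{equation}\label{newton}
(V*\nu)'(r)=-\frac{m_\nu(r)}{4\pi r^2},\qquad\|(-\Delta)^{-1/2}\nu\|_2^2=\int_0^\infty\frac{m_\nu(r)^2}{4\pi r^2}dr .
\end{equation}
We write $\nu\preceq\nu'$ if $m_\nu\le m_{\nu'}$, and we set $D_\lambda\nu:=\lambda^3\nu(\lambda\,\cdot\,)$. Let $\mathcal C$ be the set of non-zero, bounded, integrable, radial non-increasing functions. For $\nu\in\mathcal C$ and $\lambda\ge1$,
\begin{equation}\label{three}
0\le rm_\nu'\le3m_\nu,\qquad\text{and hence}\qquad\nu\preceq D_\lambda\nu\preceq\lambda^3\nu .
\end{equation}
We equip $\mathcal C$ with the metric
\[
d(\nu,\nu'):=\min\{\log\lambda\;|\;\lambda\ge1,\ \nu\preceq\lambda D_\lambda\nu',\ \nu'\preceq\lambda D_\lambda\nu\}.
\]
By \eqref{three}, $d\le\|\log(m_\nu/m_{\nu'})\|_\infty\le4d$. The functions $m_\nu$ are exactly the non-zero, bounded, concave Lipschitz functions of $r^3$ that vanish at $0$. Therefore $(\mathcal C,d)$ is complete.

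For $\nu\in\mathcal C$ the potential $V*\nu$ has a Coulomb tail, so $-\Delta-V*\nu$ has a ground state. We denote its square by $\Gamma\nu$ and its energy by $\epsilon(\nu)<0$.

\begin{lem}\label{lem:mono}
\textup{(a)} Let $W_1,W_2$ be bounded radial potentials vanishing at infinity, such that $-\Delta-W_i$ has a ground state $\psi_i$ with energy $e_i<0$. If $W_2-W_1$ is non-increasing, then $\psi_1^2\preceq\psi_2^2$.

\textup{(b)} If $\nu\in\mathcal C$, then $\Gamma\nu\in\mathcal C$ and $(\Gamma\nu)'(r)<0$ for $r>0$. If $d(\nu,\nu')\le\log\lambda$, then $\Gamma\nu\preceq D_\lambda\Gamma\nu'$ and $|\epsilon(\nu)|\le\lambda^2|\epsilon(\nu')|$.
\end{lem}

\begin{proof}
The Wronskian $r^2(\psi_1\psi_2'-\psi_1'\psi_2)$ vanishes at $0$ and at $\infty$. Its derivative is $r^2\psi_1\psi_2(W_1+e_1-W_2-e_2)$, and the last factor is non-decreasing. So the Wronskian is non-positive, and $\psi_2/\psi_1$ is non-increasing. Both functions are normalized, and (a) follows.

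The same argument applied to $(r^2\psi')'=-r^2(V*\nu+\epsilon(\nu))\psi$ gives $\psi'<0$, since $V*\nu$ is strictly decreasing. The potential $V*(\lambda D_\lambda\nu')=\lambda^2(V*\nu')(\lambda\,\cdot\,)$ has ground state density $D_\lambda\Gamma\nu'$ and energy $\lambda^2\epsilon(\nu')$. If $\nu\preceq\lambda D_\lambda\nu'$, then by \eqref{newton} it exceeds $V*\nu$ by a non-negative, non-increasing function. Thus (b) follows from (a).
\end{proof}

Let $I\subset\R$ be a closed interval of length at least $1$, possibly unbounded. On the space of bounded continuous maps $I\to\mathcal C$, with the supremum metric, we define
\[
(\mathcal T\nu)_t:=\int_Ie^{-|t-s|}\,\Gamma\nu_s\,ds .
\]
Let $\nu_{\Pek}:=2\psP^2$, so that $\Gamma\nu_{\Pek}=\psP^2$. By Lemma \ref{lem:mono}(b), all the $\Gamma\nu_s$ lie between two fixed dilates of $\psP^2$ in the order $\preceq$. In particular they are uniformly bounded functions. Thus $\mathcal T\nu$ is a bounded map into $\mathcal C$. It is continuous, since $d((\mathcal T\nu)_t,(\mathcal T\nu)_s)\le|t-s|$.

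\begin{lem}\label{lem:fix}
The map $\mathcal T$ is a contraction with constant $3/4$. Its fixed point $\nu^I$ satisfies $d(\nu^I_t,\nu_{\Pek})\le C$, and $\nu^\R_t=\nu_{\Pek}$. If $t\in I$, and $I$ and $I'$ have the same intersection with $[t-L,t+L]$, then
\begin{equation}\label{local}
d(\nu_t^I,\nu_t^{I'})\le Ce^{-c\sqrt L}.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $d(\nu_s,\nu_s')\le\log\lambda$ for all $s$. By Lemma \ref{lem:mono}(b) and \eqref{three},
\[
(\mathcal T\nu)_t\preceq D_\lambda(\mathcal T\nu')_t=D_{\lambda^{1/4}}D_{\lambda^{3/4}}(\mathcal T\nu')_t\preceq\lambda^{3/4}D_{\lambda^{3/4}}(\mathcal T\nu')_t .
\]
By symmetry this proves the contraction property. Next, $(\mathcal T\nu_{\Pek})_t$ is the multiple of $\nu_{\Pek}$ by $\frac12\int_Ie^{-|t-s|}ds\in[\frac14,1]$. Hence $d(\nu^I_t,\nu_{\Pek})\le4\log4$, and $\nu_{\Pek}$ is the fixed point for $I=\R$.

Let $\delta(s):=d(\nu_s^I,\nu_s^{I'})$, and suppose that $I$ and $I'$ agree on $[s-l,s+l]$ for some $l\ge1$. The functions $m_{\Gamma\nu}$ that occur are all uniformly comparable. Restricting the integrals that define $\nu^I_s$ and $\nu_s^{I'}$ to this window therefore changes them by at most $Ce^{-l}$ in the metric $d$. The argument above then gives
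\[
\delta(s)\le\tfrac34\sup_{|s'-s|\le l}\delta(s')+Ce^{-l}.
\]
Iterating this $\lfloor\sqrt L\rfloor$ times with $l=\sqrt L$ yields \eqref{local}.
\end{proof}

For $I=[0,T]$ we set
\[
\nu_t:=\nu^I_t,\quad\rho_t=\psi_t^2:=\Gamma\nu_t,\quad e_t:=\epsilon(\nu_t),\quad\bp:=\Sigma[\rho],\quad W_t:=V*\nu_t=W_{\bp_t}.
\]
We write $h_t$, $\mathcal R_t$ and $K_t$ for the operators associated with $\bp_t$. Uniqueness of the fixed point gives $\psi_{T-t}=\psi_t$. By Lemma \ref{lem:fix} and \eqref{newton},
\begin{equation}\label{unif}
-e_t\asymp1,\quad W_t\asymp\frac1{1+r},\quad F_t:=-W_t'\asymp\min\{r,r^{-2}\},\quad\|W_t-W_s\|_\infty\le C|t-s| .
\end{equation}
The potentials $W_t$, for all $t$ and $T$, therefore lie in a compact subset of $L^\infty$ consisting of potentials with a Coulomb tail. Hence $h_t$ has a universal spectral gap above $e_t$.

By \eqref{unif} and the maximum principle, $\psi_t\le Ce^{-c|x|}$. Since $\nu_t$ is an average of the $\rho_s$, an elliptic bootstrap gives
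\begin{equation}\label{decay}
|\partial^\beta\psi_t(x)|\le C_\beta e^{-c|x|}
\end{equation}
for every multi-index $\beta$. Also $\rho_t\ge c$ on a ball of universal radius, and so \eqref{Sigma} implies
\begin{equation}\label{nT}
n_T:=\|\partial_1\bp\|^2=\frac16\iint e^{-|t-s|}\ip{\rho_t}{\rho_s}\,ds\,dt\asymp T .
\end{equation}

Finally, let $U$ be a real potential whose norm $\|U\|_{\mathrm f}$ as a map $H^1\to H^{-1}$ is below a small universal constant. By perturbation theory $h_t-U$ has a universal gap, and its ground state is a Lipschitz function of $U$ with values in $H^1$. Moreover,
\begin{equation}\label{pert}
\infspec(h_t-U)=e_t-\ip{\psi_t}{U\psi_t}-\ip{U\psi_t}{\mathcal R_tU\psi_t}+O(\|U\|_{\mathrm f}^3).
\end{equation}

\subsection{The Hessian of $\AT$}

\begin{prop}\label{prop:hess}
The operator $\KT$ associated with $\bp$ satisfies \eqref{hess}.
\end{prop}

\begin{proof}
The Hilbert--Schmidt norm of $(1-\Delta)^{-1/2}f(-\Delta)^{-1/2}$ is at most $C\|f\|_2$, and $0\le\mathcal R_t\le C(1-\Delta)^{-1}$. Hence $\KT\ge0$ and $\Tr\KT=\frac12\int_0^T\Tr K_t\,dt\le CT$.

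Let $\chi_t:=2\psi_t\mathcal R_t\psi_t$. This operator is the derivative of the ground state density with respect to the potential $W$, and
\[
\ip\xi{\KT\xi}=\frac12\int_0^T\ip{W_{\xi_t}}{\chi_tW_{\xi_t}}dt,\qquad\KT\xi=\Sigma[\chi W_\xi].
\]
Covariance under translations and dilations gives
\begin{equation}\label{cov}
\chi_t\partial_jW_t=\partial_j\rho_t,\qquad\chi_t(2W_t+x\cdot\nabla W_t)=3\rho_t+x\cdot\nabla\rho_t .
\end{equation}
The first identity shows that $\KT\partial_j\bp=\partial_j\bp$. Since $\KT$ commutes with rotations, it suffices to treat each spherical harmonic separately. We denote its degree by $\ell$.

\smallskip
\emph{The case $\ell=0$.} For radial $\xi\in L^2$ let $q:=-4\pi r^2W_\xi'$ and $d\mu:=dr/(4\pi r^2)$. Then
\[
\|\xi\|_2^2=\frac14\int q^2d\mu,\qquad W_\xi=\int\one_{B_r}\,q(r)\,d\mu(r).
\]
The kernel $k_t(r,r'):=\ip{\one_{B_r}}{\chi_t\one_{B_{r'}}}$ is symmetric, and it is non-negative by Lemma \ref{lem:mono}(a). Put $p_t:=m_{\nu_t}+rm_{\nu_t}'>0$. Integrating the second identity in \eqref{cov} over $B_r$ gives
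\[
\int k_t(r,r')p_t(r')\,d\mu(r')=rm_{\rho_t}'(r).
\]
The Schur test then yields
\[
\ip{W_\xi}{\chi_tW_\xi}\le\int\beta_tq^2\,d\mu,\qquad\beta_t:=rm_{\rho_t}'/p_t .
\]
For fixed $r$, the fixed point equation and \eqref{three} give
\[
\int_0^Te^{-|t-s|}\beta_sp_s\,ds=rm_{\nu_t}'\le\tfrac34p_t .
\]
By a second Schur test, the kernel $\frac12\beta_t^{1/2}e^{-|t-s|}\beta_s^{1/2}$ has norm at most $3/8$ on $L^2([0,T])$. Equivalently, $\int\beta_tq_t^2dt$ is at most $3/8$ times the squared norm of $t\mapsto q_t(r)$ in the scalar version of $\HT$. Integrating over $r$, we find $\KT\le3/4$ on radial paths.

\smallskip
\emph{The case $\ell\ge1$.} The function $g:=-\psi_t'>0$ solves $(h_t+2r^{-2}-e_t)g=F_t\psi_t$. The ground state representation therefore gives $h_t-e_t\ge F_t\psi_t/g$ on every sector with $\ell\ge1$. Inverting this inequality, we obtain $\chi_t\le M_t:=|\rho_t'|/F_t$ on these sectors. By the min-max principle, the eigenvalues of $\KT$ in the sector are bounded by those of the operator $\mathcal L_\ell$ on $L^2(dt\,r^2dr)$ with kernel
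\[
M_t(r)^{1/2}e^{-|t-s|}V_\ell(r,r')M_s(r')^{1/2},\qquad V_\ell(r,r'):=\frac1{2\ell+1}\,\frac{\min\{r,r'\}^\ell}{\max\{r,r'\}^{\ell+1}} .
\]
Differentiating $W_t=\int e^{-|t-s|}V*\rho_s\,ds$ shows that $u_0:=M^{1/2}F>0$ satisfies $\mathcal L_1u_0=u_0$. Hence $\|\mathcal L_1\|=1$. For $\ell\ge2$ we have $V_\ell\le\frac35V_1$, and so $\|\mathcal L_\ell\|\le3/5$.

It remains to bound the second eigenvalue of $\mathcal L_1$. Write $z=(t,r)$ and $d\varpi:=u_0^2\,dt\,r^2dr$. The $t$-marginal of $\varpi$ has density $(4\pi)^{-1}\ip{\rho_t}{\nu_t}\asymp1$. By \eqref{unif}, $V_1(r,r')\ge cF_t(r)F_s(r')$. Therefore
\begin{align*}
\ip{fu_0}{(1-\mathcal L_1)fu_0}&=\frac12\iint\frac{e^{-|t-s|}V_1(r,r')}{F_t(r)F_s(r')}\,(f(z)-f(z'))^2\,d\varpi\,d\varpi'\\
&\ge c\iint e^{-|t-s|}(f(z)-f(z'))^2\,d\varpi\,d\varpi' .
\end{align*}
Divide $[0,T]$ into $\lfloor T\rfloor$ equal intervals $I_i$, and let $a_i$ be the $\varpi$-average of $f$ over $\{t\in I_i\}$. The last expression is at least
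\[
c\sum_i\int_{t\in I_i}(f-a_i)^2d\varpi+c\sum_i(a_{i+1}-a_i)^2\ge cT^{-2}\int(f-a_1)^2d\varpi .
\]
Thus $\mathcal L_1\le1-cT^{-2}$ on the orthogonal complement of $u_0$, which completes the proof.
\end{proof}

\subsection{Uniqueness and Coercivity}

\begin{lem}\label{lem:conn}
If the open set $\mathcal O:=\{\AT<a\}$ is not empty, then it is connected and contains $\bp$.
\end{lem}

\begin{proof}
Let $\varphi\in\mathcal O$. Since $t\mapsto\varphi_t$ is continuous, there is a step function $t\mapsto f_t$ for which the right side of \eqref{square} is less than $a$. We can take each $f_t$ normalized, non-negative, Lipschitz and compactly supported. By \eqref{square}, the segment from $\varphi$ to $\Sigma[f^2]$ lies in $\mathcal O$, and $\mathcal P(f)<a$.

Let $H$ be a half-space containing the origin, and let $\tilde x$ be the reflection of $x$ in $\partial H$. The polarization $f^H(x)$ equals $\max\{f(x),f(\tilde x)\}$ on $H$ and $\min\{f(x),f(\tilde x)\}$ off $H$. It preserves $\|f\|_2$ and $\|\nabla f\|_2$, and it does not decrease $\ip{f_t^2}{V*f_s^2}$ (see \cite{BrSo}). Hence
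\[
\AT(\Sigma[(f^H)^2])\le\mathcal P(f^H)\le\mathcal P(f)<a .
\]
Now translate $\partial H$ away from the origin. Then $f^H$ varies continuously in $L^{12/5}$, and it equals $f$ once $H$ contains the supports of all $f_t$. So $\Sigma[(f^H)^2]$ lies in the same component of $\mathcal O$ as $\varphi$.

By \cite{VS}, there is a sequence of such half-spaces whose iterated polarizations converge in $L^p$ to the symmetric decreasing rearrangement, for every non-negative function in $L^p$, $1\le p<\infty$. The rearrangement satisfies $\mathcal P(f^*)\le\mathcal P(f)$ by the P\'olya--Szeg\H{o} and Riesz inequalities. It follows that $\Sigma[\rho^{(0)}]$, with $\rho^{(0)}:=(f^*)^2$, also lies in the component of $\varphi$.

Finally, define $\nu^{(n)}_t:=\int_0^Te^{-|t-s|}\rho^{(n)}_sds$ and $\rho^{(n+1)}_t:=\Gamma\nu_t^{(n)}$. By \eqref{square} and its equality case, $\AT\le\AT(\Sigma[\rho^{(n)}])$ on the segment from $\Sigma[\rho^{(n)}]$ to $\Sigma[\rho^{(n+1)}]$. By Lemmas \ref{lem:mono} and \ref{lem:fix} and by \eqref{newton}, $\Sigma[\rho^{(n)}]\to\bp$ in $\HT$. Hence $\bp$ belongs to $\mathcal O$, and to the component of $\varphi$.
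\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cl}, (i) and (ii)]
By Lemma \ref{lem:conn}, $\bp$ is a minimizer, and (ii) is Proposition \ref{prop:hess}. We have $\|W_{\xi_t}\|_{\mathrm f}\le C\|\xi_t\|_2\le C\|\xi\|$. So \eqref{Sigma} and \eqref{pert} give, for small $\|\xi\|$,
\[
\AT(\bp+\xi)=A_T+\ip\xi{(1-\KT)\xi}+O(\|\xi\|^3),
\]
with a universal error constant.

Let $\dist(\varphi,\MT)\le c_0T^{-2}$, with $c_0$ small. The distance is attained, since $\bp^y\rightharpoonup0$ as $|y|\to\infty$ and $\|\bp\|\ge c$. After a translation, $\varphi=\bp+\xi$ with $\Pi\xi=0$ and $\|\xi\|=\dist(\varphi,\MT)$. By \eqref{hess},
\[
\AT(\varphi)-A_T\ge cT^{-2}\dist^2(\varphi,\MT).
\]
In particular, the set $\{\AT<A_T+cc_0^2T^{-6}\}$ contains no point at distance exactly $c_0T^{-2}$ from $\MT$. It is connected and contains $\bp$, so it contains no point at a larger distance either. This proves \eqref{coerc} and identifies the set of minimizers.
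\end{proof}

\subsection{The Limit $T\to\infty$}

\begin{proof}[Proof of Theorem \ref{thm:cl}, (iii)]
By \eqref{square}, the family $(\psi_t)$ minimizes $\mathcal P$, with minimal value $A_T$. Stationarity under dilations gives $\|\bp\|^2=2\int\|\nabla\psi_t\|_2^2dt=-2A_T$. Since $A_T=\|\bp\|^2+\int e_tdt$, we obtain
\begin{equation}\label{virial}
A_T=\frac13\int_0^Te_t\,dt=\frac23\int_0^{T/2}e_t\,dt\le-cT .
\end{equation}
We define $S$ and $\psi_*$ by \eqref{Sformula}, using the fixed point for $I=[0,\infty)$. The integral converges by Lemma \ref{lem:mono}(b) and \eqref{local} with $I'=\R$. Next we apply \eqref{local} to $[0,T]$ and $[0,\infty)$, with $t\le T/2$ and $L=T/2$. This gives the bound on $A_T$ in \eqref{limit}. It also gives the bound on $\psi^{(T)}_0-\psi_*$ in $L^2$, and hence in $L^1$ by \eqref{decay}.

If $\hat\nu\ge0$, the semigroup generated by $\Delta+V*\nu$ preserves positivity in momentum space. The ground state and its square then have non-negative Fourier transforms. Starting the iteration $\mathcal T$ from a Gaussian, we find that $\hat\nu_t\ge0$ at the fixed point, and that $\hat\psi_*\ge0$. In the equation $(P^2-e_0)\hat\psi_*=(2\pi)^{-3}\hat W_0*\hat\psi_*$ we have $\hat W_0>0$ near the origin. So the zero set of $\hat\psi_*$ is both open and closed, and therefore empty.

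\smallskip
\emph{Upper bound on $S$.} Let $\sigma_\lambda:=(-\Delta)^{-1/2}D_\lambda\psP^2$ and $m:=m_{\psP^2}$. For $\lambda\ge3/4$, \eqref{newton}, \eqref{three} and an integration by parts give
\[
\|\partial_\lambda\sigma_\lambda\|_2^2=\frac1{4\pi\lambda}\int_0^\infty m'^2dr\le\frac3{4\pi\lambda}\int_0^\infty\frac{mm'}rdr=\frac3{2\lambda}\|\phP\|_2^2\le2\|\phP\|_2^2 .
\]
We use the trial family $f_t^2=D_{\lambda_t}\psP^2$, with $\lambda_t=1-\frac14e^{-\min\{t,T-t\}}$. By \eqref{scal},
\[
\mathcal P(f)-T\eP=|\eP|\int_0^T\Big[(1-\lambda_t)^2+(e^{-t}+e^{t-T})\lambda_t\Big]dt+\frac14\iint e^{-|t-s|}\|\sigma_{\lambda_t}-\sigma_{\lambda_s}\|_2^2\,ds\,dt .
\]
Letting $T\to\infty$, we obtain $S/\|\phP\|_2^2\le\frac1{32}+\frac78+\frac1{48}=\frac{89}{96}<0.93$.

\smallskip
\emph{Lower bound on $S$.} Let $x_t:=\|\bp_t\|_2/\|\phP\|_2$ and $Y(x):=2x^2-3x^{4/3}+1\ge0$. By \eqref{scal} and the symmetry $t\mapsto T-t$,
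\[
\frac{A_T-T\eP}{\|\phP\|_2^2}\ge2x_0^2+\int_0^{T/2}\big(2\dot x_t^2+Y(x_t)\big)dt\ge2x_0^2+\Big|\int_{x_0}^{x_{T/2}}\sqrt{8Y(x)}\,dx\Big| .
\]
By \eqref{local}, $x_{T/2}\to1$. With upper limit $1$, the right side is minimal at $x_0^{4/3}=1/3$. Substituting $z=x^{2/3}$, and writing $z_0=3^{-1/2}$, we get
\[
\frac S{\|\phP\|_2^2}\ge2z_0^3+3\sqrt2\int_{z_0}^1(1-z)\sqrt{z+2z^2}\,dz .
\]
The square root is concave. Replacing it by its chord shows that the integral exceeds $0.1179$. Since $2z_0^3>0.384$, the right side exceeds $0.88$.
\end{proof}

We also need rough bounds on $J_T$. Let $b:=\frac12\Tr\big(1-\sqrt{1-K_{\phP}}\big)$.

\begin{lem}\label{lem:J}
We have $c\le J_T\le e^{CT^3}$ and $\liminf_{T\to\infty}T^{-1}\log J_T\ge b$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{hess} and \eqref{nT}. For the second, we use the expansion
\[
-\log\det(1-\KT+\Pi)=\sum_{n\ge1}\frac{\Tr\KT^n-3}n,
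\]
whose terms are non-negative. With $t_{n+1}=t_1$,
\[
\Tr\KT^n=\int_{[0,T]^n}\Tr(K_{t_1}\cdots K_{t_n})\prod_{i=1}^n\tfrac12e^{-|t_i-t_{i+1}|}\,dt_i .
\]
By \eqref{local}, $W_t\to W_{\phP}$ uniformly as $\min\{t,T-t\}\to\infty$. The Hilbert--Schmidt bound in the proof of Proposition \ref{prop:hess} then gives $K_t\to K_{\phP}$ in trace norm. Hence
\[
\lim_{T\to\infty}T^{-1}\Tr\KT^n=\Tr K_{\phP}^n\int_\R(1+\tau^2)^{-n}\frac{d\tau}{2\pi}.
\]
The claim follows from Fatou's lemma and the identity $-\int_\R\log(1-\frac\kappa{1+\tau^2})\frac{d\tau}{2\pi}=1-\sqrt{1-\kappa}$, valid for $0\le\kappa\le1$.
\end{proof}

\section{Proof of Main Results}\label{sec:main}

Throughout this section $\alpha$ is large, and
\begin{equation}
1\le T\le\alpha^{1/20},\qquad\eta:=\alpha^{-1/3},\qquad L:=\alpha^3,\qquad R:=\alpha^4 .
\end{equation}

\subsection{The Gaussian Representation}
We describe a field $\varphi$ by the function $u_\varphi:=(1-\Delta)^{-1}W_\varphi$. The potential is then defined as a quadratic form,
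\begin{equation}\label{form}
\ip f{W_\varphi g}=\int\big(u_\varphi\,\bar fg+\nabla u_\varphi\cdot\nabla(\bar fg)\big),\qquad\text{so that}\qquad\|W_\varphi\|_{\mathrm f}\le C\|u_\varphi\|_{C^1}.
\end{equation}
For paths of fields we use the norm
\[
|\varphi|_*:=\sup_{x\in\R^3}\,(1+|x|/R)^{-1}\big\|(u_\varphi,\nabla u_\varphi)(\,\cdot\,,x)\big\|_{C^{2/5}([0,T])},
\]
with H\"older quotients taken over $|t-s|\le1$. The function $(1+|k|)|k|^{-1}(1+k^2)^{-1}$ is square integrable, so $\|u_\varphi\|_{C^1}\le C\|\varphi\|_2$. Together with \eqref{Sigma} and \eqref{decay}, this gives
\begin{equation}\label{star}
\begin{gathered}
|\xi|_*\le C\|\xi\|,\qquad|\xi^y|_*\le(1+|y|/R)|\xi|_*,\qquad|\bp|_*\le C,\qquad|\bp^z-\bp|_*\le C|z|,\\
|\ip{\partial^\beta\bp}\xi|\le C_\beta T|\xi|_*,\qquad\ip\xi{\KT\xi}\le CT|\xi|_*^2 .
\end{gathered}
\end{equation}
The third and fourth bounds hold because $\bp_t$ and $\nabla\bp_t$ are bounded and Lipschitz in $t$, with values in $L^2$. The forms in the second line extend by continuity to the completion $\mathcal B$ of $\HT$ in the norm $|\cdot|_*$.

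Let $\mathbb P$, with expectation $\E$, be the law of the centered Gaussian field with
\[
\E\big[W_{\varphi_t}(x)W_{\varphi_s}(y)\big]=\alpha^{-2}e^{-|t-s|}V(x-y).
\]
The field $\alpha(u_\varphi,\nabla u_\varphi)$ is stationary, with a law that does not depend on $\alpha$. Its increments have variance at most $C(|t-s|+|x-y|)$. By the theorems of Kolmogorov and Fernique, its H\"older norm of any order less than $1/2$ on a space-time cube of side $2$ has Gaussian tails. A union bound over cubes gives $\mathbb P(\alpha|\varphi|_*>s)\le CTR^3e^{-cs^2}$ for $s\ge1$. Hence
\begin{equation}\label{fern}
\E\exp(c\alpha^2|\varphi|_*^2)\le\alpha^C .
\end{equation}
Thus $\mathbb P$ is a translation invariant Gaussian measure on $\mathcal B$. Its Cameron--Martin space is $\HT$, with norm $\sqrt2\alpha\|\cdot\|$. We refer to \cite{Bog} for the standard facts on such measures.

For a ball $B$, let $\mathcal U_B$ be the propagator from time $0$ to time $T$ of the equation $\partial_tf=-\alpha^2h_{\varphi_t}f$, with form domain $H_0^1(B)$. We set
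\[
N_B^P(\varphi):=\ip{e^{-iP\cdot x}\one_B}{\mathcal U_B\,e^{-iP\cdot x}\one_B}.
\]
By \eqref{form} and the energy estimate, $N_B^P$ depends continuously on $u_\varphi\in C([0,T];C^1(\bar B))$. For fields that are smooth in $x$, the Feynman--Kac formula gives
\[
N_B^P(\varphi)=\int_B\mathsf E_x\Big[e^{iP\cdot(\omega_T-\omega_0)}\exp\Big(\alpha^2\int_0^TW_{\varphi_t}(\omega_t)dt\Big);\ \omega\subset B\Big]dx .
\]
Inequalities derived from this formula extend to all $\varphi\in\mathcal B$ by mollification, and we use this without further comment. In particular, $|N^P_B|\le N_B^0\le N_{B'}^0$ for $B\subset B'$.

\begin{lem}\label{lem:box}
We have $\big|\,|B_R|^{-1}\E N_{B_R}^P-G_\alpha(P,T)\big|\le C\alpha^{-1}G_\alpha(0,T)$.
\end{lem}

\begin{proof}
The Hamiltonian with $2v$ in place of $v$ is bounded below uniformly in $\alpha\ge1$ \cite{LY}. By \eqref{FK}, $\mathsf E_0e^{4\mathcal I}\le e^{C\alpha^2T}$.

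Replace $\varphi$ by $e^{\delta\Delta}\varphi$ and carry out the Gaussian integral. This produces $\mathcal I$ with $V$ replaced by $e^{2\delta\Delta}V$, which increases to $V$ as $\delta\to0$. The second moments of the mollified $N^P_{B_R}$ are bounded by $|B_R|^2\mathsf E_0e^{4\mathcal I}$. We can therefore pass to the limit, and obtain
\[
\E N_{B_R}^P=\mathsf E_0\big[e^{iP\cdot\omega_T}e^{\mathcal I}\,|\{x\,|\,x+\omega\subset B_R\}|\big].
\]
If $\omega\subset B_L$, the volume on the right equals $|B_R|(1+O(\alpha^{-1}))$. The remaining paths have probability at most $Ce^{-c\alpha^4/T}$. They are negligible by the Cauchy--Schwarz inequality, since $G_\alpha(0,T)\ge1$.
\end{proof}

\subsection{The Outer Region}
We define the inner region as
\[
\mathcal N:=\{\varphi\in\mathcal B\;|\;|\varphi-\bp^y|_*\le\eta\text{ for some }|y|\le R+L\}.
\]

\begin{prop}\label{prop:outer}
We have $\E[N^0_{B_R};\,\varphi\notin\mathcal N]\le|B_R|\,e^{-\alpha^2A_T-\alpha}$.
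\end{prop}

\begin{proof}
Let $\varepsilon:=\alpha^{-1}\log\alpha$ and
\[
\varrho(\varphi):=\inf\{\|\xi\|\;|\;\xi\in\HT,\ |\varphi-\xi|_*<\varepsilon\}.
\]
By \eqref{fern}, $\mathbb P(|\varphi|_*<\varepsilon)\ge1/2$. Borell's inequality \cite{Bor} states that enlarging a set of measure at least $1/2$ by a Cameron--Martin ball of radius $s$ gives a set of measure at least $1-e^{-s^2/2}$. Therefore
\begin{equation}\label{borell}
\mathbb P(\varrho>s)\le e^{-\alpha^2s^2}.
\end{equation}

Let $\xi\in\HT$ satisfy $|\varphi-\xi|_*<\varepsilon$. Denote by $e_R(\xi_t)\ge e(\xi_t)$ the minimum of $0$ and the lowest Dirichlet eigenvalue of $h_{\xi_t}$ on $B_R$. By \eqref{form}, $h_{\varphi_t}\ge h_{\xi_t}-C\varepsilon(1-\Delta)$ on $H_0^1(B_R)$. By \eqref{scal},
\[
-\Delta=2h_{\xi_t}-h_{2\xi_t}\le2h_{\xi_t}+C(1+\|\xi_t\|_2^2).
\]
Hence $h_{\varphi_t}\ge e_R(\xi_t)-C\varepsilon(1+\|\xi_t\|_2^2)$ on $H^1_0(B_R)$, and
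\begin{equation}\label{Nbound}
\alpha^{-2}\log\frac{N^0_{B_R}(\varphi)}{|B_R|}\le-\int_0^Te_R(\xi_t)dt+C\varepsilon(T+\|\xi\|^2).
\end{equation}
By \eqref{scal}, the right side is at most $\frac12\|\xi\|^2+CT$, and so the left side is at most $\frac12\varrho^2+CT$. For $C_1$ large, \eqref{borell} then shows that the event $\varrho^2>C_1T$ contributes at most $|B_R|e^{-\alpha^2T}$ to the expectation. This is negligible, since $A_T<0$.

Now let $\varphi\notin\mathcal N$. We claim that
\begin{equation}\label{claim}
\|\xi\|^2+\int_0^Te_R(\xi_t)dt\ge A_T+cT^{-2}\eta^2 .
\end{equation}
By \eqref{star}, there is a universal $c_1>0$ with $\|\xi-\bp^y\|\ge c_1\eta$ for all $|y|\le R+L$. If this holds for all $y\in\R^3$, then \eqref{claim} follows from \eqref{coerc}. Otherwise $\|\xi-\bp^y\|<c_1\eta$ for some $|y|>R+L$. In that case $W_t^y\le C/L$ on $B_R$, so $e_R(\xi_t)\ge-C\eta$, and \eqref{claim} follows from \eqref{virial}.

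By \eqref{borell}, $\E[e^{\alpha^2\varrho^2};\varrho^2\le C_1T]\le1+C_1\alpha^2T$. Combining this with \eqref{Nbound} and \eqref{claim}, we get
\[
\E[N^0_{B_R};\,\varphi\notin\mathcal N,\ \varrho^2\le C_1T]\le C\alpha^2T|B_R|\exp\big(-\alpha^2(A_T+cT^{-2}\eta^2-C\varepsilon T)\big).
\]
The result follows, since $\alpha^2T^{-2}\eta^2\ge\alpha^{37/30}$ and $\alpha^2\varepsilon T\le\alpha^{21/20}\log\alpha$.
\end{proof}

\subsection{The Collective Coordinate}
For a constant $\kappa_0$ fixed in the next lemma, let
\[
j(\varphi):=(\alpha^2n_T/\pi)^{3/2}\exp(-\alpha^2\|\Pi\varphi\|^2)\,\one\{|\varphi-\bp|_*\le\kappa_0\eta\}.
\]

\begin{lem}\label{lem:coll}
There is a universal $\kappa_0$ such that
\begin{align}
\int_{|y|\le R+2L}j(\varphi^{-y})\,dy&\ge1-C\eta&&\text{for }\varphi\in\mathcal N,\label{jlow}\\
\int_{|y|\le R}j(\varphi^{-y})\,dy&\le1+C\sqrt\eta&&\text{for }\varphi\in\mathcal B.\label{jup}
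\end{align}
\end{lem}

\begin{proof}
Suppose that $\varphi^{-y_0}=\bp+\zeta$ with $|\zeta|_*\le\kappa\eta$. Define $\theta:\R^3\to\R^3$ by
\[
\theta_i(z):=n_T^{-1}\ip{\partial_i\bp^z}{\bp+\zeta},\qquad\text{so that}\qquad\|\Pi\varphi^{-y_0-z}\|^2=n_T|\theta(z)|^2 .
\]
We have $\ip{\partial_i\bp}\bp=0$ and $\ip{\partial_i\bp}{\partial_k\bp}=n_T\delta_{ik}$. By \eqref{nT} and \eqref{star}, it follows that
\begin{equation}\label{theta}
\theta(0)=O(\kappa\eta),\qquad D\theta(z)=1+O(|z|+\kappa\eta)\quad\text{for }|z|\le1 .
\end{equation}

If $\varphi\in\mathcal N$, we can take $|y_0|\le R+L$ and $\kappa=3$. By \eqref{theta}, $\theta$ maps a ball $|z|\le C\eta$ diffeomorphically onto a set containing $B_\eta$, with Jacobian $1+O(\eta)$. On this ball $|\varphi^{-y_0-z}-\bp|_*$ is bounded by a universal multiple of $\eta$, by \eqref{star}. We let $\kappa_0$ be this multiple. Changing variables from $z$ to $\theta$ gives \eqref{jlow}, since $\alpha^2n_T\eta^2\ge c\alpha^{4/3}$.

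For \eqref{jup}, let $y_0$ and $y_0+z$ be two points at which the integrand does not vanish. Then $|\bp^z-\bp|_*\le4\kappa_0\eta$. Since $\hat\nu_t(k)\ge c$ for $|k|\le c$, Plancherel's identity and \eqref{star} give
\[
cT\min\{|z|^2,1\}\le\tfrac12\|\bp^z-\bp\|^2=\ip\bp{\bp-\bp^z}\le CT\eta .
\]
Thus $|z|\le C\sqrt\eta$. On this ball $\theta$ is injective with Jacobian $1+O(\sqrt\eta)$, by \eqref{theta} with $\kappa=\kappa_0$. This proves \eqref{jup}.
\end{proof}

\subsection{The Inner Region}

\begin{prop}[Adiabatic Estimate]\label{prop:ad}
Let $\xi\in\mathcal B$ satisfy $|\xi|_*\le\kappa_0\eta$, and let $B$ be a ball with $B_L\subset B\subset B_{3R}$. Then
\[
N_B^P(\bp+\xi)=\exp\Big(\alpha^2\Big[-\int_0^Te_t\,dt+2\ip\bp\xi+\ip\xi{\KT\xi}\Big]+\Err\Big)\Big(\hat\psi_0(P)^2+O(\alpha^{-1/20})\Big),
\]
where $\Err$ is real and $|\Err|\le CT\eta\,\alpha^2|\xi|_*^2$.
\end{prop}

\begin{proof}
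Let $0\le\vartheta\le1$ be smooth and supported in $B_{4R}$, with $\vartheta=1$ on $B_{3R}$ and $|\nabla\vartheta|\le1$. On all of $\R^3$ we define
\[
U_t:=(1-\Delta)(\vartheta u_{\xi_t}),\qquad\tilde h_t:=h_t-U_t .
\]
The form of $\tilde h_t$ agrees with that of $h_{\bp_t+\xi_t}$ on $H_0^1(B)$. By \eqref{unif} and \eqref{form}, for $|t-s|\le1$,
\[
\|U_t\|_{\mathrm f}\le C|\xi|_*,\qquad\|\tilde h_t-\tilde h_s\|_{\mathrm f}\le C(|t-s|+\eta|t-s|^{2/5}).
\]
Let $\tilde\psi_t$ be the ground state of $\tilde h_t$ and $\tilde e_t\le-c$ its energy. By \eqref{decay}, $\|(W_{\xi_t}-U_t)\psi_t\|_{H^{-1}}\le Ce^{-cR}$. Hence \eqref{pert} shows that $-\alpha^2\int\tilde e_tdt$ has the form of the exponent in the statement, up to $O(\alpha^{-1})$. It thus suffices to prove
\begin{equation}\label{goal}
e^{\alpha^2\int_0^T\tilde e_tdt}N_B^P(\bp+\xi)=\hat\psi_0(P)^2+O(\alpha^{-1/20}).
\end{equation}
Let $\mathcal U(t,s)$ be the propagator of $\partial_tf=-\alpha^2(\tilde h_t-\tilde e_t)f$ on $L^2(\R^3)$, and let $\mathcal U:=\mathcal U(T,0)$. Its adjoint is the propagator of the time-reversed equation, which satisfies the same assumptions.

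\smallskip
\emph{Step 1: A bound in operator norm.} Let $\delta:=\alpha^{-4/5}\eta$. Interpolate $\tilde\psi_t$ linearly on a grid of mesh $\asymp\alpha^{-2}$ that contains $0$ and $T$, and normalize the result. This gives real unit vectors $\zeta_t$ with
\[
\|\zeta_t-\tilde\psi_t\|_{H^1}\le C\delta,\qquad\|\partial_t\zeta_t\|_2\le C\alpha^2\delta,\qquad\ip{\zeta_t}{\partial_t\zeta_t}=0 .
\]
For a solution $f_t$ with $\|f_0\|_2=1$, put $a_t:=\ip{\zeta_t}{f_t}$ and $q_t:=\ip{f_t}{(\tilde h_t-\tilde e_t)f_t}\ge0$. The norm of $f_t$ is non-increasing, and $2\alpha^2\int_0^Tq_tdt\le1$. The spectral gap gives $\|f_t-a_t\zeta_t\|_2\le C(\sqrt{q_t}+\delta)$. By the Cauchy--Schwarz inequality for the form $\tilde h_t-\tilde e_t$,
\[
|\partial_ta_t|=\big|\ip{\partial_t\zeta_t}{f_t-a_t\zeta_t}-\alpha^2\ip{\zeta_t-\tilde\psi_t}{(\tilde h_t-\tilde e_t)f_t}\big|\le C\alpha^2\delta(\sqrt{q_t}+\delta).
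\]
Therefore
\[
|a_t-a_0|\le C(\alpha\delta\sqrt T+\alpha^2\delta^2T)\le C\alpha^{-1/10}.
\]
This shows that $\|\mathcal U^*\tilde\psi_T-\tilde\psi_0\|_2\le C\alpha^{-1/10}$. By time reversal, the same bound holds for $\mathcal U\tilde\psi_0-\tilde\psi_T$. If $f_0\perp\tilde\psi_0$, then $a_0=0$, and so $\|f_T\|_2^2\le T^{-1}\int_0^T\|f_t\|_2^2dt\le C\alpha^{-1/5}$. Since $\|\tilde\psi_t-\psi_t\|_2\le C\eta$ and $\psi_T=\psi_0$, the operator $X:=\mathcal U-|\psi_0\rangle\langle\psi_0|$ satisfies $\|X\|\le C\alpha^{-1/10}$.

\smallskip
\emph{Step 2: A weighted bound.} Let $w:=(C_2+\min\{|x|,3R\})^4$, so that $|\nabla w|\le4w/C_2$. By \eqref{unif}, $\tilde h_t-\tilde e_t\ge c-C\one_{B_C}$. For a large universal $C_2$ we thus have
\[
\partial_t\|wf_t\|_2^2=-2\alpha^2\big(\ip{wf_t}{(\tilde h_t-\tilde e_t)wf_t}-\|f_t\nabla w\|_2^2\big)\le-c\alpha^2\|wf_t\|_2^2+C\alpha^2\|f_t\|_2^2 .
\]
As $\|w\|_\infty\le C\alpha^{16}$, it follows that $\|w\,\mathcal U(T,T/2)\|\le C$. By time reversal, $\|\mathcal U(T/2,0)w\|\le C$. Hence $\|wXw\|\le C$, and the three lines theorem gives $\|w^{1/2}Xw^{1/2}\|\le C\alpha^{-1/20}$. Since $\|w^{-1/2}\one_{B_{3R}}\|_2\le C$, we conclude that
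\begin{equation}\label{free}
\ip g{\mathcal Ug}=|\ip{\psi_0}g|^2+O(\alpha^{-1/20})\qquad\text{whenever }|g|\le\one_{B_{3R}}.
\end{equation}

\smallskip
\emph{Step 3: The boundary condition.} Take $g=e^{-iP\cdot x}\one_B$. The difference between $\ip g{\mathcal Ug}$ and the left side of \eqref{goal} is bounded by the Feynman--Kac weight, for $\mathcal U$, of the paths that have both endpoints in $B$ and leave $B$. We split these paths into two classes.

Those with an endpoint outside $B_{L/2}$ have weight at most
\[
\ip{\one_B}{\mathcal U\one_B}-\ip{\one_{B_{L/2}}}{\mathcal U\one_{B_{L/2}}}=O(\alpha^{-1/20}),
\]
by \eqref{free} and \eqref{decay}. The others travel a distance of at least $L/2$. Since $-\Delta-2W_t-2U_t\ge-C$, the Cauchy--Schwarz inequality bounds their weight by $C|B_L|\exp(C\alpha^2T-c\alpha^4/T)$. Now \eqref{goal} follows from \eqref{free} and \eqref{decay}.
\end{proof}

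\subsection{Proof of Theorem \ref{thm:G}}
Let $Q:=\alpha^3J_Te^{-\alpha^2A_T}$. We first show that, for any ball $B_L\subset B\subset B_{3R}$,
\begin{equation}\label{inner}
\E[j\,N_B^P]=Q\big(\hat\psi_0(P)^2+O(\alpha^{-1/20})\big).
\end{equation}
The shift $\varphi=\bp+\xi$ produces the Cameron--Martin factor $\exp(-\alpha^2\|\bp\|^2-2\alpha^2\ip\bp\xi)$. Its linear term cancels the one in Proposition \ref{prop:ad}. Since $\Pi\bp=0$, the quadratic terms combine to $\alpha^2\ip\xi{(\KT-\Pi)\xi}$.

Expand $\xi$ in an eigenbasis of $\KT-\Pi$. The series converges almost surely in $\mathcal B$, and its coefficients are independent with variance $(2\alpha^2)^{-1}$. Hence
\[
e^{\alpha^2\ip\xi{(\KT-\Pi)\xi}}\,d\mathbb P=\det(1-\KT+\Pi)^{-1/2}\,d\mathbb P',
\]
where $\mathbb P'$ is a centered Gaussian probability measure. We obtain
\begin{equation}\label{tilt}
\E[j\,N_B^P]=Q\;\E'\Big[e^{\Err}\big(\hat\psi_0(P)^2+O(\alpha^{-1/20})\big);\ |\xi|_*\le\kappa_0\eta\Big].
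\end{equation}
By \eqref{hess}, the covariance of $\mathbb P'$ is at most $CT^2$ times that of $\mathbb P$. Expectations of convex functions increase with the covariance, so \eqref{fern} gives
\[
\E'\exp(cT^{-2}\alpha^2|\xi|_*^2)\le\alpha^C .
\]
In particular, $\mathbb P'(|\xi|_*>\kappa_0\eta)\le e^{-\alpha}$. Since $T^3\eta\le\alpha^{-11/60}$, Jensen's inequality also gives
\[
\E'\exp(CT\eta\,\alpha^2|\xi|_*^2)\le\alpha^{CT^3\eta}=1+O(\alpha^{-1/20}).
\]
As $|e^{\Err}-1|\le e^{|\Err|}-1$, \eqref{inner} now follows from \eqref{tilt}.

By translation invariance, $\E[j(\varphi^{-y})N_{B_R}^P(\varphi)]=\E[j\,N^P_{B_R-y}]$. If $|y|\le R+2L$, then $B_R-y\subset B_{3R}$. Combining \eqref{jlow}, \eqref{inner}, Proposition \ref{prop:outer} and $J_T\ge c$, we find
\begin{equation}\label{upper}
\E N_{B_R}^0\le|B_R|\,Q\big(\hat\psi_0(0)^2+C\alpha^{-1/20}\big).
\end{equation}
If $|y|\le R-L$, then also $B_L\subset B_R-y$. With the constant from \eqref{jup}, let
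\[
\Xi(\varphi):=(1+C\sqrt\eta)^{-1}\int_{|y|\le R-L}j(\varphi^{-y})\,dy\in[0,1].
\]
Then \eqref{inner} gives
\[
\E[\Xi\,N_{B_R}^P]=|B_R|\,Q\big(\hat\psi_0(P)^2+O(\alpha^{-1/20})\big).
\]
Subtracting the case $P=0$ from \eqref{upper}, we obtain
\[
\big|\E[(1-\Xi)N_{B_R}^P]\big|\le\E[(1-\Xi)N_{B_R}^0]\le C|B_R|\,Q\,\alpha^{-1/20}.
\]
The last two displays and Lemma \ref{lem:box}, applied first with $P=0$, prove \eqref{Gasy}.\qed

\subsection{Proof of Theorem \ref{thm:Z}}\label{sec:Z}
We use two known results. The constant $b$ was defined before Lemma \ref{lem:J}.

\begin{known}
\textup{(a) (\cite{BS1,MMS})} As $\alpha\to\infty$, $E_\alpha=\eP-b\alpha^{-2}+o(\alpha^{-2})$.

\textup{(b) (\cite[Corollary 1.4]{Mit})} There is $\gamma>0$ such that, for large $\alpha$, the second min-max value of $\HH(0)$ is at least $E_\alpha+\gamma\alpha^{-2}$.
\end{known}

We first extend (b) to non-zero momenta.

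\begin{lem}\label{lem:gap}
For large $\alpha$ and all $P$, the second min-max value of $\HH(P)$ is at least $E_\alpha+\frac\gamma9\alpha^{-2}$.
\end{lem}

\begin{proof}
In the $Q$-space representation we have $|e^{-\tau\HH(P)}f|\le e^{-\tau\HH(0)}|f|$, by an argument going back to \cite{Gr}. Indeed, $e^{-\tau(P-P_f)^2}$ is a Gaussian average of the operators $e^{iP\cdot y}e^{-iP_f\cdot y}$, and $e^{-iP_f\cdot y}$ preserves positivity. With an ultraviolet cutoff on $v$, the semigroup of $\mathbb N-a(v)-a^\dagger(v)$ also preserves positivity. The inequality follows from the Trotter formula and removal of the cutoff.

Let $\Psi$ be the ground state of $\HH(0)$. Letting $\tau\to0$, we obtain for normalized $f$
\[
\ip f{(\HH(P)-E_\alpha)f}\ge\ip{|f|}{(\HH(0)-E_\alpha)|f|}\ge\gamma\alpha^{-2}\big(1-\ip{|\Psi|}{|f|}^2\big).
\]
Let $f_1,f_2$ be orthonormal. The average of $|z_1f_1+z_2f_2|$ over the unit sphere of $\mathbb C^2$ is the function $\frac23(|f_1|^2+|f_2|^2)^{1/2}$, whose norm is $\frac23\sqrt2$. So the span of $f_1$ and $f_2$ contains a unit vector $f$ with $\ip{|\Psi|}{|f|}^2\le8/9$. The claim follows from the min-max principle.
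\end{proof}

From now on $P$ ranges over a bounded set, on which the constants may depend. By Theorem \ref{thm:cl}(iii), $\hat\psi_*\ge c$ on this set. Let $T_0:=(\log\alpha)^3$. For $T_0\le T\le\alpha^{1/20}$, Theorem \ref{thm:G} and \eqref{limit} give
\begin{equation}\label{long}
G_\alpha(P,T)=\alpha^3J_T\,\hat\psi_*(P)^2\,e^{-\alpha^2(T\eP+S)}\big(1+O(\alpha^{-1/20})\big).
\end{equation}
Let $\mu_P$ be the spectral measure of $\alpha^2(\HH(P)-E_\alpha)$ in the state $\Omega$, and let
\[
g(T):=\int e^{-Tx}d\mu_P(x)=e^{\alpha^2TE_\alpha}G_\alpha(P,T).
\]
By \eqref{long}, Lemma \ref{lem:J} and Theorem A(a),
\[
g(T_0)\le e^{-\alpha^2S+C(\log\alpha)^9},\qquad g(T)\ge e^{-\alpha^2S-o(T)}\quad\text{for }\alpha^{1/40}\le T\le\alpha^{1/20}.
\]
For such $T$ and large $\alpha$, it follows that
\[
\int_{x\ge\gamma/9}e^{-Tx}d\mu_P(x)\le e^{-\gamma(T-T_0)/9}g(T_0)\le e^{-\gamma T/10}g(T).
\]
So $\mu_P$ has mass below $\gamma/9$. By Lemma \ref{lem:gap}, this mass is a single atom, which belongs to the ground state of $\HH(P)$. Therefore
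\[
G_\alpha(P,T)=Z_\alpha(P)\,e^{-\alpha^2TE_\alpha(P)}\big(1+O(e^{-\gamma T/10})\big).
\]
The energy drops out of the ratio $G_\alpha(P,T)^2/G_\alpha(P,2T)$. Using \eqref{long}, we arrive at
\begin{equation}\label{final}
Z_\alpha(P)=\frac{J_T^2}{J_{2T}}\,\hat\psi_*(P)^2\,\alpha^3e^{-S\alpha^2}\big(1+O(\alpha^{-1/20})\big)\qquad\text{for }\alpha^{1/40}\le T\le\tfrac12\alpha^{1/20}.
\end{equation}

The left side of \eqref{final} does not depend on $T$, while $c_T:=J_T^2/J_{2T}$ does not depend on $\alpha$. Given a large $T$, we apply \eqref{final} with $P=0$ and $\alpha=(4T)^{20}$. This shows that $c_{T'}/c_T=1+O(1/T)$ for $T\le T'\le2T$. Summing over dyadic intervals, we see that $\log c_T$ converges, and that $c_T=C_*(1+O(1/T))$ with $0<C_*<\infty$. The choice $T=\frac12\alpha^{1/20}$ in \eqref{final} gives \eqref{Zasy}, and completes the proof of Theorem \ref{thm:Z}.\qed

\end{document}
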